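\documentclass[11pt,oneside]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bu}{\mathbf u}
\newcommand{\ex}{\mathbf e}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Polynomial ergodic averages in nilpotent groups near $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

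\begin{abstract}
We prove that polynomial ergodic averages for transformations generating a nilpotent group of any step converge almost everywhere on $L(\log L)^3$. On a probability space the maximal function maps this class into $L^1$. Its norm on $L^p$ is $O((p-1)^{-3})$ as $p\to1$.
\end{abstract}
\maketitle

\section{Introduction}

Bourgain's polynomial ergodic theorem \cite{B1,B3} holds on $L^p$ for every $p>1$ and fails on $L^1$ \cite{BM}. One would like to know how close to $L^1$ it remains true. One would also like to replace commuting transformations by transformations generating a nilpotent group, as proposed by Furstenberg and by Bergelson and Leibman \cite{BL}. Our starting point is the article of S{\l}omian \cite{Sl}, which gives bootstrap proofs of the seminorm inequalities for discrete Radon averages on $\ell^p(\ZZ^d)$. That approach is carried out for fixed $p$, and it relies on the Fourier transform and the Ionescu--Wainger theorem \cite{IW}. Here we use a different method to address both questions at once.

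Let $(X,\mu)$ be a $\sigma$-finite measure space, and let $T_1,\dots,T_d$ be invertible measure preserving transformations which generate a nilpotent group. Let $\cP=(\cP_1,\dots,\cP_d)\colon\ZZ^k\to\ZZ^d$ be a polynomial mapping, and write $T^{\cP(m)}:=T_1^{\cP_1(m)}\cdots T_d^{\cP_d(m)}$. For a nonempty bounded open convex set $\Omega\subset\RR^k$ put $\Lambda_t:=t\Omega\cap\ZZ^k$ and
\begin{equation}\label{avg}
A_tf(x):=\frac1{|\Lambda_t|}\sum_{m\in\Lambda_t}f(T^{\cP(m)}x),\qquad A_*f:=\sup_{t>0}|A_tf|,
\end{equation}
with $A_t=0$ if $\Lambda_t$ is empty. For the coordinate shifts on $\ZZ^d$ these are the Radon averages of \cite{Sl}. Our main result reads as follows.

\begin{theorem}\label{main}
There is a constant $C$, depending only on $d$, $k$, $\deg\cP$, $\Omega$ and the step of the group, such that for every measurable $f$ and every $\lambda>0$
\begin{equation}\label{modular}
\int_{\{A_*f>\lambda\}}A_*f\,d\mu\le C\int_{\{|f|>\lambda/C\}}|f|\log^3\Big(e+\frac{|f|}\lambda\Big)\,d\mu,
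\end{equation}
and for every $p\in(1,\infty)$
\begin{equation}\label{Lp}
\|A_*f\|_{L^p(X)}\le C\Big(\frac p{p-1}\Big)^3\|f\|_{L^p(X)}.
\end{equation}
Moreover, $\lim_{t\to\infty}A_tf$ exists almost everywhere whenever $\int_X|f|\log^3(e+|f|)\,d\mu<\infty$ or $f\in L^p(X)$ for some $p\in(1,\infty)$.
\end{theorem}

The exponent $3$ does not depend on the step, the degree or the number of variables. On a probability space \eqref{modular} shows that $A_*f$ is integrable for $f\in L(\log L)^3$, so it is a polynomial version of Wiener's dominated ergodic theorem. We do not claim that the exponent is optimal, and the theorem concerns averages of one function only; see Section~\ref{remarks}.

\subsection{Historical background}
Buczolich and Mauldin \cite{BM} showed that averages along the squares can diverge for $f\in L^1$, and LaVictoire \cite{La} extended this to higher powers and to the primes. Positive results in Orlicz classes were obtained by Seeger, Tao and Wright \cite{STW} for continuous Radon averages and by Trojan \cite{Tr} for the primes. For nonlinear polynomials, the closest result we know in the literature is due to Mousavi \cite[Theorem 7.2]{Mo}. It is a maximal estimate along the squares with a Young function of size $t\exp(C\sqrt{\log t\log\log t})$.

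In the nilpotent setting, norm convergence holds for any number of functions by Walsh's theorem \cite{Wa}. The pointwise statement is the Furstenberg--Bergelson--Leibman conjecture. For one function in $L^p$, $p>1$, it was proved in step two by Ionescu, Magyar, Mirek and Szarek \cite{IMMS}. For arbitrary step and $k=1$ it was proved very recently in \cite{N1}, and a solution is also announced in \cite{N2}. For non-commuting transformations we know of no earlier result outside $\bigcup_{p>1}L^p$. Our proof does not use these theorems.

We prove Theorem~\ref{main} by estimating high moments of the linearized adjoint of $A_*$, in the manner of the classical proof of the dual Doob inequality \cite{Ga}. This requires that a product of $n$ adjoint averages be close to a sum of periodic functions, with good dependence on $n$. The main new tool is a family of arithmetic Sobolev norms, defined by Fourier expansion in the time variable $m$. Multiplication by an adjoint average almost preserves the norm of order $\eta$, with a loss that is only quadratic in $\eta$ (Lemma~\ref{sobolev}). The conjugation by exponential weights used there is in the spirit of Combes and Thomas \cite{CT}. The large scales are treated with factorial moduli and the Rademacher--Menshov inequality, following \cite{B1,MT,Sl}.

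\section{Preliminaries}

\subsection{Basic notation}
We write $[N]:=\{1,\dots,N\}$ and $\ex(\theta):=e^{2\pi i\theta}$, and $\EE$ denotes an average. The letters $c,C$ and the constants implicit in $\lesssim$ are positive and may vary from line to line. They depend only on $k$, $\Omega$ and the integer $s$ introduced below.

Since $\Omega$ is convex, for large $t$ and $t\le t'\le2t$ we have
\begin{equation}\label{lattice}
|\Lambda_t|\simeq t^k,\qquad|\Lambda_t\triangle(\Lambda_{t'}+n)|\lesssim(|n|+|t-t'|+1)\,t^{k-1}.
\end{equation}
Also, each residue class modulo $q\le t$ contains a proportion $q^{-k}(1+O(q/t))$ of $\Lambda_t$.

\subsection{Lifting procedure}
We use a variant of the Magnus embedding. Let $\cR$ be the ring generated over $\ZZ$ by $\mathsf x_1,\dots,\mathsf x_k,\mathsf y_1,\dots,\mathsf y_k$, where the $\mathsf x_i$ commute with each other, the $\mathsf y_i$ commute with each other, and all monomials of degree greater than $s$ vanish. Let $\cG$ be the nilpotent group generated by
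\[
a_i:=1+\mathsf x_i,\qquad b_i:=1+\mathsf y_i .
\]
Write $a^m:=\prod_ia_i^{m_i}$, and similarly $b^m$. Let $\chi\colon\cG\to\ZZ^k$ be the homomorphism with $\chi(a^m)=\chi(b^m)=m$, and set
\[
G:=\ker\chi,\qquad g(m):=b^{-m}a^m\in G .
\]

\begin{lemma}
For some $s$ depending only on $d,k,\deg\cP$ and the step, there is a measure preserving action of $G$ on $X$ in which $g(m)$ acts as $(T^{\cP(0)})^{-1}T^{\cP(m)}$.
\end{lemma}

\begin{proof}
The free nilpotent group $\Gamma$ of the given step on $d$ generators acts on $X$. It embeds in a group of $l\times l$ upper unitriangular integer matrices. The word $T^{\cP(m)}$ lifts to $\omega(m)\in\Gamma$, whose entries are polynomials of degree at most $K:=l(\deg\cP+1)$.

Consider the group of maps $(y,m)\mapsto(\phi(m)y,m+n)$ of $\Gamma\times\ZZ^k$, where $\phi\colon\ZZ^k\to\Gamma$ and $n\in\ZZ^k$. It acts on $X\times\ZZ^k$ by the same formula. It also acts on functions $v\colon\ZZ^k\to\QQ^l$ by $((\phi,n)v)(m+n)=\phi(m)v(m)$. Put $W:=(\omega,0)$, $\alpha_i:=(1,e_i)$ and $\beta_i:=W^{-1}\alpha_iW$.

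Let $V$ be the space of polynomial vectors with $\deg v_r\le K(l+1-r)$. Both $W$ and the $\alpha_i$ preserve $V$, and they are unitriangular in the monomial basis ordered by $r$ and then by degree. The group they generate acts faithfully on $V$, since $V$ contains all vectors of degree at most one. For $s=\dim V$, the substitution $\mathsf x_i\mapsto\alpha_i-1$, $\mathsf y_i\mapsto\beta_i-1$ defines a ring homomorphism on $\cR$. Hence $\cG$ acts on $X\times\ZZ^k$. The subgroup $G$ preserves $X\times\{0\}$, and $\beta^{-m}\alpha^m(y,0)=(\omega(0)^{-1}\omega(m)y,0)$.
\end{proof}

Replacing $f$ by $f\circ T^{\cP(0)}$, we assume from now on that $G$ acts on $X$ and that
\[
A_tf(x)=\EE_{m\in\Lambda_t}f(g(m)x).
\]
For any $G$-space $Z$, the group $\cG$ acts on $Z\times\ZZ^k$ by
\begin{equation}\label{induced}
\gamma(y,m):=(a^{-m-\chi(\gamma)}\gamma a^my,\ m+\chi(\gamma)).
\end{equation}
We have $(y,m)=a^m(y,0)=b^m(x,0)$, where $x=g(m)y$. Thus the $a_i$ shift $m$ and fix $y$, while the $b_i$ shift $m$ and fix $x$. An element $\gamma\in G$ fixes $m$ and sends $x$ to $b^{-m}\gamma b^mx$.

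\subsection{Length and smoothing operators}
For $\gamma\in\cG$ let $\gamma_r$ be its homogeneous part of degree $r$, and let $\|\gamma_r\|$ be the $\ell^1$ norm of its coefficients. Put
\[
|\gamma|:=\max_{1\le r\le s}\max_{\pm}\big(r!\,\|(\gamma^{\pm1})_r\|\big)^{1/r},\qquad \cG_r:=\{\gamma:\gamma_1=\dots=\gamma_{r-1}=0\}.
\]
The binomial theorem gives $|\gamma\gamma'|\le|\gamma|+|\gamma'|$, so $|g(m)|\lesssim|m|$. Expanding $\gamma'(\gamma-1)\gamma'^{-1}$ and $z^n=\sum_i\binom ni(z-1)^i$, we get
\begin{equation}\label{conj}
|\gamma'\gamma\gamma'^{-1}|\lesssim|\gamma|^{1/s}(|\gamma|+|\gamma'|)^{1-1/s},\qquad|z^n|\lesssim|z|\,|n|^{1/r}\quad(z\in\cG_r).
\end{equation}

The length extends to the real group of elements of $\cR\otimes\RR$ with constant term $1$. There, by compactness and scaling, a ball of radius $2L$ is covered by $O(1)$ translates of the ball of radius $L/2$. Hence the balls in any subgroup $H\le\cG$ are doubling, with a constant independent of $H$. Let $\sigma_{H,L}$ be the probability measure on $H$ proportional to $e^{-|\gamma|/L}$. It is symmetric, and
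\begin{equation}\label{sigma}
\sum_\gamma\sigma_{H,L}(\gamma)e^{|\gamma|/(2L)}\lesssim1,\qquad
\sigma_{H,L}(\gamma\gamma'),\ \sigma_{H,L}(\gamma'\gamma)\le e^{|\gamma|/L}\sigma_{H,L}(\gamma')\quad(\gamma,\gamma'\in H).
\end{equation}
In particular, translation by $\gamma\in H$ changes $\sigma_{H,L}$ by $O(|\gamma|/L)$ in $\ell^1$.

Let $H(q):=\{\gamma\in H:\gamma\equiv1\bmod q\}$. We have $\gamma^{s!q}\in\cG(q)$ for all $\gamma\in\cG$, so $g(m)\bmod q$ has period $s!q$. The group $G$ is finitely generated and $G(q)$ has index at most $q^C$. We can therefore fix in each coset $\gamma G(q)$ of $G$ a representative $\langle\gamma\rangle_q$ of length $O(q^C)$. By \eqref{sigma}:
\begin{equation}\label{equi}
\text{if $q\mid q'$, the image of $\sigma_{G(q),L}$ in $G(q)/G(q')$ is uniform up to $O(q'^C/L)$ in $\ell^1$.}
\end{equation}

For $\nu\in\ell^1(G)$ write $\cT_\nu f(x):=\sum_\gamma\nu(\gamma)f(\gamma x)$. We abbreviate $\sigma_{q,L}:=\sigma_{G(q),L}$ and $\Theta_{q,L}:=\cT_{\sigma_{q,L}}$. The \emph{reduction of $\nu$ modulo $q$} is its image $\bar\nu$ under $\gamma\mapsto\langle\gamma\rangle_q$. Since $G(q)$ is normal, \eqref{sigma} gives the following bound for operator norms on $L^2(X)$:
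\begin{equation}\label{reduce}
\|\cT_{\nu-\bar\nu}\Theta_{q,L}\|+\|\Theta_{q,L}\cT_{\nu-\bar\nu}\|\lesssim L^{-1}\sum_\gamma|\nu(\gamma)|(|\gamma|+q^C).
\end{equation}
Finally, $\sigma_{q,L}$ is a convex combination of uniform measures on balls. Calder\'on's maximal ergodic theorem for doubling balls \cite{Ca} gives, uniformly in $q$,
\begin{equation}\label{HL}
\big\|\sup_L|\Theta_{q,L}f|\big\|_2\lesssim\|f\|_2 .
\end{equation}

\subsection{Periodic functions}
A function on $G$ has \emph{period $q$} if it factors through $G/G(q)$. For periodic functions, the mean, the inner product and the norm $\|\cdot\|$ refer to the uniform measure on such a quotient.

The natural map $G/G(q)\to\prod_{p^e\|q}G/G(p^e)$ is injective. The factors have coprime orders and each projection is onto, so the map is an isomorphism. Let $\cW_{p^e}$ consist of the functions of period $p^e$ that are orthogonal to those of period $p^{e-1}$, and let $\cW_q:=\bigotimes_{p^e\|q}\cW_{p^e}$. These spaces are mutually orthogonal, and $\bigoplus_{q'\mid q}\cW_{q'}$ is the space of functions of period $q$.

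Let $\Pi_M$ be the orthogonal projection onto $\cV_M:=\bigoplus_{q\le M}\cW_q$. The space $\cV_M$ is translation invariant, and $\cV_M\cV_{M'}\subset\cV_{MM'}$. For $\Psi\in\cV_M$, treating each component separately and using \eqref{equi}, we get
\begin{equation}\label{VM}
\|\Psi\|_\infty\le M^C\|\Psi\|,\qquad\Big|\sum_\gamma\sigma_{1,L}(\gamma)\Psi(\gamma)-\EE\Psi\Big|\lesssim M^CL^{-1}\|\Psi\|.
\end{equation}

\subsection{Weyl's inequality for unitary representations}
Let $\pi$ be a unitary representation of $\cG$, let $N\in\NN$ and let $\delta\in(0,1/2]$. Put
\[
F_a:=\prod_{i=1}^k\big|\EE_{n\in[N]}\pi(a_i^n)\big|^2,\qquad F_b:=\prod_{i=1}^k\big|\EE_{n\in[N]}\pi(b_i^n)\big|^2 .
\]
We call a vector $w$ \emph{$H$-smooth} if $\|w\|\le1$ and $\|\pi(\gamma)w-w\|\le\delta^{-C}(|\gamma|/N)^c$ for all $\gamma\in H$. The constants in this definition will change a bounded number of times. Two facts follow at once from \eqref{conj} and \eqref{sigma}.
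\begin{itemize}
\item[(S1)] Let $H$ be normal and $w$ be $H$-smooth. If $\nu$ is a probability measure with $\sum\nu(\gamma)|\gamma|\lesssim N$, then $\pi(\nu)w$ is $H$-smooth.
\item[(S2)] Let $w$ be $H$-smooth, $\|v\|\le1$ and $|\langle v,w\rangle|\ge\delta^C$. Then there is $C'$ such that $|\langle\pi(\sigma_{H,L})v,w\rangle|\ge\delta^C/2$ for all $L\le\delta^{C'}N$. For $L=\delta^{C'}N$ the vector $\pi(\sigma_{H,L})v$ is $H$-smooth.
\end{itemize}
The next result is a quantitative relative of Leibman's structure theory of unitary actions \cite{Le}.

\begin{proposition}\label{inverse}
Let $N\ge\delta^{-C}$ and $\|v\|\le1$. If $\|F_aF_bv\|\ge\delta$ or $\|F_bF_av\|\ge\delta$, then there are $q\le\delta^{-C}$ and a $\cG(q)$-smooth vector $w$ with $|\langle v,w\rangle|\ge\delta^C$.
\end{proposition}

\begin{proof}
\emph{Step 1: a central series.} For $\gamma\in\cG_r$ the commutator $[\gamma,\gamma']:=\gamma^{-1}\gamma'^{-1}\gamma\gamma'$ lies in $\cG_{r+1}$, and its part of degree $r+1$ is $\gamma_r\gamma_1'-\gamma_1'\gamma_r$. By the Baker--Campbell--Hausdorff formula, $\gamma_r$ is a Lie polynomial in the $\mathsf x_i,\mathsf y_i$. Hence the rational span of $\{\gamma_r:\gamma\in\cG_r\}$ has a basis formed by the degree $r$ parts of left-normed commutators $[c_1,\dots,c_r]$ of generators.

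Adding these basis vectors one at a time, we obtain a chain of normal subgroups from $\{1\}$ to $\cG$. Consecutive members $H\subset H'$ satisfy $\cG_{r+1}\subset H\subset H'\subset\cG_r$ for some $r$. There is a commutator $z=[c_1,\dots,c_r]\in H'$ and a homomorphism $\lambda\colon H'\to\QQ$ with kernel $H$ and $\lambda(z)=1$. It is given by a fixed rational linear form in $\gamma_r$.

We prove the assertion with $H(q)$ in place of $\cG(q)$, by induction along the chain. For $H=\{1\}$ take $w=v$. Assume the assertion for $H$, and suppose, by symmetry, that $\|F_aF_bv\|\ge\delta$.

\emph{Step 2: smoothing $v$.} We have $\|F_bF_a(F_aF_bv)\|\ge\delta^2$. So there are $q\le\delta^{-C}$ and an $H(q)$-smooth $w$ with $|\langle v,F_bF_aw\rangle|\ge\delta^C$. By (S1) and (S2), for some $L=\delta^CN$ the vector $v_0:=\pi(\sigma_{H(q),L})v$ is $H(q)$-smooth and satisfies $\|F_aF_bv_0\|\ge\delta^C$.

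Let $S:=F_bF_aF_aF_b$. Then $\eta_1:=\|S^rv_0\|\ge\langle Sv_0,v_0\rangle^r\ge\delta^C$. In the $i$-th copy of $S$ from the left, mark a factor $F_a$ or $F_b$ according to the type of the generator $c_i$. Let $v_i$ be the result of applying to $v_0$ this factor and everything to its right, and put $v_{r+1}:=v_0$. For $1\le i\le r$ we have
\[
\eta_1\le\|v_i\|\le1,\qquad\|\pi(c_i^h)v_i-v_i\|\le2|h|/N .
\]
Moreover, $v_i$ is an average of vectors $\pi(\gamma')v_{i+1}$ with $|\gamma'|\lesssim N$.

\emph{Step 3: building the commutator.} Put $\eta_{i+1}:=\eta_i^2/8$, $z_i:=[c_1,\dots,c_i]$ and $q_1:=s!q$. Let $\varepsilon\le\eta_1/4$ be a power of $\delta$ to be chosen. Put $N_1:=\lfloor\varepsilon N/q_1\rfloor$, and $N_i:=\lfloor\eta_iN/8\rfloor$ for $i\ge2$. Call an integer $t$ \emph{$i$-admissible} if there are $\kappa(h)\in\cG(q)$, $h\in[N_i]$, of length $O(\varepsilon^cN)$ such that
\[
\kappa(h)\equiv z_i^{th}\pmod{\cG_{i+1}},\qquad\|\EE_h\pi(\kappa(h))v_i\|\ge\eta_i/2 .
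\]
The choice $\kappa(h)=c_1^{q_1h}$ shows that $q_1$ is $1$-admissible.

Let $t$ be $i$-admissible. Then $\|\EE_h\pi(\kappa(h)\gamma')v_{i+1}\|\ge\eta_i/2$ for some $\gamma'$ with $|\gamma'|\lesssim N$. Squaring gives
\begin{equation}\label{square}
\EE_{h,h'}\langle\pi(\gamma_{h,h'})v_{i+1},v_{i+1}\rangle\ge2\eta_{i+1},\qquad\gamma_{h,h'}:=\gamma'^{-1}\kappa(h')^{-1}\kappa(h)\gamma'.
\end{equation}
Each $\gamma_{h,h'}$ lies in $\cG(q)$, has length $O(\varepsilon^cN)$ by \eqref{conj}, and equals $z_i^{t(h-h')}$ modulo $\cG_{i+1}$.

Suppose that $i<r$. For at least $\eta_{i+1}N_i$ values of $h-h'$ there is $\gamma=\gamma_{h,h'}$ with $|\langle\pi(\gamma)v_{i+1},v_{i+1}\rangle|\ge\eta_{i+1}$. For $n\in[N_{i+1}]$ the number
\[
\langle\pi([\gamma,c_{i+1}^n])v_{i+1},\pi(\gamma^{-1})v_{i+1}\rangle=\langle\pi(\gamma)\pi(c_{i+1}^n)v_{i+1},\pi(c_{i+1}^n)v_{i+1}\rangle
\]
is within $\eta_{i+1}/2$ of $\langle\pi(\gamma)v_{i+1},v_{i+1}\rangle$. So the elements $[\gamma,c_{i+1}^n]$ show that $t(h-h')$ is $(i+1)$-admissible. It follows that $t=q_1t_1\cdots t_{r-1}$ is $r$-admissible for at least $\delta^CN^{r-1}$ tuples with $|t_i|\le N$.

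For such $t$ consider \eqref{square} with $i=r$. Since $|t(h-h')|\le\varepsilon N^r$ and $q_1\mid t$, we can write $\gamma_{h,h'}=z^{t(h-h')}\gamma''$ with $\gamma''\in H(q)$ and $|\gamma''|\lesssim\varepsilon^cN$. The $\eta_i$ do not depend on $\varepsilon$, and $v_0$ is $H(q)$-smooth. We can therefore choose $\varepsilon$ so that
\[
\|\EE_{h\in[N_r]}\pi(z^{th})v_0\|^2\ge\eta_{r+1}.
\]

\emph{Step 4: conclusion.} Consider the spectral measure of $v_0$ for $\pi(z)$. On a set of $\theta$ of measure at least $\delta^C$, we have $\|\theta q_1t_1\cdots t_{r-1}\|_{\RR/\ZZ}\le\delta^{-C}/N$ for $\delta^CN^{r-1}$ tuples.

Recall Vinogradov's lemma \cite[Lemma 3.2]{GT}. If $\|\alpha n\|_{\RR/\ZZ}\le\beta$ for $\rho N$ integers $|n|\le N$, where $\beta\le c\rho$ and $N\ge C\rho^{-C}$, then $\|l\alpha\|_{\RR/\ZZ}\lesssim\rho^{-C}\beta/N$ for some positive integer $l\lesssim\rho^{-C}$. We apply it $r-1$ times, together with the pigeonhole principle. This yields a multiple $q_2\le\delta^{-C}$ of $q_1$ such that $\|q_2\theta\|_{\RR/\ZZ}\le\delta^{-C}N^{-r}$ on a set of spectral measure at least $\delta^C$. Hence $\|\Phi v_0\|\ge\delta^C$, where
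\[
\Phi:=\EE_{n\in[M]}\pi(z^{q_2n}),\qquad M:=\lfloor\delta^CN^r\rfloor\le N^r/q_2 .
\]

The vector $w':=\Phi^*\Phi v_0$ is $H(q)$-smooth by (S1). Let $q'$ be $q_2$ times a common denominator of the coefficients of $\lambda$, and let $\gamma\in H'(q')$. Then $\lambda(\gamma)\in q_2\ZZ$ and $|\lambda(\gamma)|\lesssim|\gamma|^r$. So $\gamma=z^{\lambda(\gamma)}\gamma''$ with $\gamma''\in H(q)$ and $|\gamma''|\lesssim|\gamma|$. Since $\|\pi(z^{\lambda(\gamma)})w'-w'\|\le2|\lambda(\gamma)|/M$, the vector $w'$ is $H'(q')$-smooth. By (S1) so is $\pi(\sigma_{H(q),L})w'$, and its inner product with $v$ equals $\|\Phi v_0\|^2$.
\end{proof}

Let $\pi$ be finite dimensional, and let $P_a$, $P_b$ be the projections onto the vectors fixed by all the $a_i$, respectively all the $b_i$. Letting $N\to\infty$, we obtain for unit vectors $v$:
\begin{equation}\label{finite}
\|P_aP_bv\|\ge\delta\ \Longrightarrow\ \text{$v$ is not orthogonal to the $\cG(q)$-fixed vectors for some $q\le\delta^{-C}$.}
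\end{equation}
We now pass from the inverse theorem to a decomposition by the Hahn--Banach theorem, as in \cite{KMT}.

\begin{corollary}\label{weyl}
Let $2\le R\le t$, $h\in L^2(X)$ and $u:=A_t^*h$. Then
\begin{equation}\label{decomp}
u=h_0+\sum_{1\le q\le R}\Theta_{q,t/R}h_q,\qquad\|h_0\|_2\lesssim R^{-c}\|h\|_2,\qquad\sum_{1\le q\le R}\|h_q\|_2\le R\|h\|_2 .
\end{equation}
Moreover, there are functions $\bu_x\in\cV_R$, $x\in X$, such that for every $\gamma\in G$
\begin{equation}\label{model}
\|u(\gamma x)-\bu_x(\gamma)\|_{L^2(d\mu(x))}\lesssim\big(R^{-c}+R^C(1+|\gamma|)/t\big)\|h\|_2 .
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $R=\delta^{-C_*}$ is large, where $C_*$ is a large constant. By the Hahn--Banach theorem, \eqref{decomp} follows from
\[
\|A_tf\|_2\le\delta\|f\|_2+R\max_{q\le R}\|\Theta_{q,t/R}f\|_2 .
\]
To prove this, suppose that $\|f\|_2=\|f'\|_2=1$ and $\langle A_tf,f'\rangle\ge\delta$. On $X\times\ZZ^k$, with the action \eqref{induced}, put
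\[
v(y,m):=|\Lambda_t|^{-1/2}f(g(m)y)\one_{\Lambda_t}(m),\qquad v'(y,m):=|\Lambda_t|^{-1/2}f'(y)\one_{\Lambda_t}(m).
\]
Then $\langle v,v'\rangle\ge\delta$. By \eqref{lattice}, $\|F_bv-v\|+\|F_av'-v'\|\lesssim(N/t)^{1/2}$. Thus $\|F_aF_bv\|\ge\delta/2$ for $N=\lfloor c\delta^2t\rfloor$.

Proposition~\ref{inverse} and (S2) give $\|\pi(\sigma_{q,L})v\|\ge\delta^C$ with $q\le\delta^{-C}$ and $L=\delta^Ct$. So $\|\cT_{\sigma'}f\|_2\ge\delta^C$, where $\sigma'$ is the conjugate of $\sigma_{q,L}$ by $b^m$ for some $m\in\Lambda_t$. By \eqref{conj} and \eqref{sigma}, the vector $\cT_{\sigma'}^2f$ is $G(q)$-smooth, and its inner product with $f$ is at least $\delta^C$. Now (S2) gives $\|\Theta_{q,t/R}f\|_2\ge1/R$ if $C_*$ is large enough.

For \eqref{model}, put $\bu_x(\gamma):=\sum_q(\Theta_{q,t/R}h_q)(\langle\gamma\rangle_qx)$ and apply \eqref{reduce} to a point mass.
\end{proof}

\subsection{Arithmetic Sobolev norms}
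In this subsection $p$ denotes a prime. For a periodic function $\phi$ on $\ZZ^k$, a periodic function $\Psi$ on $G$ and $\eta\in\RR$, put
\[
\|\phi\|_\eta^2:=\sum_{\theta\in(\QQ/\ZZ)^k}\operatorname{ord}(\theta)^{2\eta}|\hat\phi(\theta)|^2,\qquad\|\Psi\|_\eta^2:=\EE_{y\in G}\|\Psi(g(\cdot)y)\|_\eta^2 .
\]
Write $\|\Psi\|_\eta^2=\langle\cS_\eta\Psi,\Psi\rangle$. On functions of a given period, $\cS_\eta$ is a linear combination of left translations. So it preserves every $\cW_q$. Since $g(m)\bmod p^e$ depends only on $m$ modulo a power of $p$, its restriction to $\cW_q$ is the tensor product of its restrictions to the spaces $\cW_{p^e}$, $p^e\|q$. For $\eta\ge0$ we have $1\le\cS_\eta\le(s!M)^{2\eta}$ on $\cV_M$.

\begin{lemma}\label{sobolev}
There is $c_*\in(0,1)$ such that for $0\le\eta\le c_*$ and $\Psi\in\cW_q$,
\[
\|\Psi\|_\eta\gtrsim q^{c_*\eta}\|\Psi\|\qquad\text{and}\qquad\|\cS_\eta\Psi\|_{-\eta}\le q^{C\eta^2}\|\Psi\|_\eta .
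\]
\end{lemma}

\begin{proof}
Fix $p^e$, and choose $E$ with $a_i^{p^E},b_i^{p^E}\in\cG(p^e)$. By \eqref{induced}, $\cG$ acts on $G/G(p^e)\times(\ZZ/p^E\ZZ)^k$. Let $\pi$ be the corresponding representation. The map $\iota\Psi(y,m):=\Psi(g(m)y)$ is an isometry onto the range of $P:=P_b$. Let $\Delta_l$ be the projection onto the frequencies in $m$ of order $p^l$, and put $B^\eta:=\sum_lp^{l\eta}\Delta_l$. Then $\cS_\eta=\iota^*B^{2\eta}\iota$.

We begin with the second inequality. The substitution $a_i\mapsto a_i^{p^l}$, $b_i\mapsto b_i$ comes from an endomorphism of $\cR$. So we may apply \eqref{finite} to its composition with $\pi$. Let $l'>l$, and suppose that $\|\Delta_lPv\|\ge\delta$ for a unit vector $v$ in the range of $\Delta_{l'}$. Then $v$ is not orthogonal to the vectors fixed by all $a_i^{p^ls!q'}$, for some $q'\le\delta^{-C}$. This forces $p^{l'-l}\le s!\delta^{-C}$. Hence
\[
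\|\Delta_lP\Delta_{l'}\|\lesssim p^{-c|l-l'|}.
\]
Put $P(\eta):=B^\eta PB^{-\eta}$. Summing along the diagonals, we get for small $\eta$, uniformly in $p$,
\[
\|P(\eta)-P\|\lesssim\sum_{n\ge1}(p^{n\eta}-1)p^{-cn}\lesssim\eta .
\]
An idempotent has block form $\left(\begin{smallmatrix}1&Z\\0&0\end{smallmatrix}\right)$ with respect to its range and the orthogonal complement of its range. Therefore
\[
\|P(\eta)\|^2=1+\|P(\eta)-P(\eta)^*\|^2\le1+C\eta^2 .
\]
On the other hand, $P(\eta)=(B^\eta\iota)(B^{-\eta}\iota)^*$. The polar decompositions of the two factors give $\|P(\eta)\|=\|\cS_{-\eta}^{1/2}\cS_\eta^{1/2}\|$. Taking the tensor product over the at most $\log_2q$ primes dividing $q$ proves the second inequality.

For the first inequality let $\Psi\in\cW_{p^e}$ and $\|\Psi\|=1$. Suppose that $\|(\Delta_0+\dots+\Delta_l)\iota\Psi\|\ge1/2$. Then some frequency of order at most $p^l$ carries a component of norm at least $p^{-kl/2}/2$. Twist $\pi$ by the character which is trivial on the $b_i$ and makes this component fixed by the $a_i$. This character is trivial on $\cG(p^l)$. By \eqref{finite}, $\iota\Psi$ is not orthogonal to the $G(p^lq')$-fixed vectors for some $q'\le(2p^l)^C$. So $\Psi$ is not orthogonal to the functions of period $p^lq'$. Hence $p^e\le(2p^l)^{C'}$ for a constant $C'$.

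If $p^e>4^{C'}$, this is impossible for $l=\lfloor e/(2C')\rfloor$. In that case
\[
\|\Psi\|_\eta^2\ge\tfrac14+\tfrac34p^{e\eta/C'}\ge p^{3e\eta/(4C')}.
\]
For the finitely many remaining prime powers we use $\cS_\eta\ge1$. Taking tensor products finishes the proof.
\end{proof}

The reason for introducing these norms is that functions of $y$ commute with Fourier multipliers in $m$. The next lemma expresses this.

\begin{lemma}\label{mult}
Let $|h|\le1$, $u:=A_t^*h$, $t^{1-1/s}\le L\le t$ and $0\le\eta\le1$. For $x\in X$ and $\Psi,\Phi\in\cV_M$,
\[
\Big|\sum_\gamma\sigma_{1,L}(\gamma)u(\gamma x)\Psi(\gamma)\overline{\Phi(\gamma)}\Big|\le\|\Psi\|_\eta\|\Phi\|_{-\eta}+CM^C\Big(\frac{t^{1-1/s}}L\Big)^{1/2}\|\Psi\|\,\|\Phi\| .
\]
\end{lemma}

\begin{proof}
Put $\sigma:=\sigma_{1,L}$ and $\Xi:=\Psi\overline\Phi$. The sum equals
\[
\EE_{m\in\Lambda_t}\sum_{y\in G}\sigma(g(m)y)\,h(yx)\,\Xi(g(m)y).
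\]
Consider the component of $\Xi$ in $\cW_q$, $q\le M^2$, and let $n\in[s!q]^k$. Replace $m$ by $m+n$, using \eqref{lattice}. Then replace $\sigma(g(m+n)y)$ by $\sigma(g(m)y)$, using \eqref{sigma} and
\[
|g(m+n)g(m)^{-1}|=|b^{-m}g(n)b^m|\lesssim qt^{1-1/s}.
\]
Average over $n$ and sum over $q$. Up to an acceptable error, this replaces $\Xi(g(m)y)$ by the mean of $\Xi(g(\cdot)y)$. By Parseval's identity, that mean has modulus at most $\|\Psi(g(\cdot)y)\|_\eta\|\Phi(g(\cdot)y)\|_{-\eta}$.

Now apply the Cauchy--Schwarz inequality in $y$. The squares of the two factors are functions of $y$ in $\cV_{M^2}$, bounded by $CM^C\|\Psi\|^2$ and $CM^C\|\Phi\|^2$. Their means are $\|\Psi\|_\eta^2$ and $\|\Phi\|_{-\eta}^2$, so \eqref{VM} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}
Put $M_j:=A_{2^j}$ and $M_*f:=\sup_{j\ge0}M_j|f|$. Our main task is to show that
\begin{equation}\label{goal}
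\int(M_*f-3\cdot4^{-n})_+\,d\mu\lesssim n^3\int f\,d\mu
\end{equation}
for every integer $n\ge2$ and every integrable $f$ with $0\le f\le1$. The first $O(n^3)$ scales are estimated trivially. The intermediate scales, up to $j=2^{O(n)}$, and the remaining large scales are both handled by the following lemma.

\subsection{A moment estimate}
\begin{lemma}\label{moment}
Let $n\ge2$ and $\Delta\in\NN$, and let $\cJ$ be a finite set of integers. Let $K$ and $B_j$, $j\in\cJ$, be operators of the form $\cT_\nu$ with $\nu$ a probability measure. Assume the following. Whenever $1\le r<n$, the numbers $i<j_1<\dots<j_r$ in $\cJ$ are congruent modulo $\Delta$, and $E_0,\dots,E_r$ are subsets of a set $E$ of finite measure, we have
\begin{equation}\label{absorb}
\int_{E_0}B_iU\,d\mu\le C\int_{E_0}KU\,d\mu+|\cJ|^{-n}\mu(E),\qquad U:=\prod_{l=1}^rB_{j_l}^*\one_{E_l}.
\end{equation}
Then $\int(\max_{j\in\cJ}B_jf-4^{-n})_+\,d\mu\lesssim n\Delta\int f\,d\mu$ for every integrable $f$ with $0\le f\le1$.
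\end{lemma}

\begin{proof}
The set where the maximum exceeds $4^{-n}$ has finite measure. Partition it into sets $E_j$ on which the maximum is attained at $j$. Restrict $j$ to one residue class modulo $\Delta$, and let $E$ be the union of the corresponding sets. Put $u_j:=B_j^*\one_{E_j}$, $u:=\sum_ju_j$ and
\[
I_r:=\sum_{j_1<\dots<j_r}\int u_{j_1}\cdots u_{j_r}\,d\mu .
\]
We have $I_1=\mu(E)$ and $\int u_iU\,d\mu=\int_{E_i}B_iU\,d\mu$. The $E_i$ are disjoint and $K$ preserves integrals. So \eqref{absorb} gives $I_{r+1}\le CI_r+\mu(E)$, and hence $I_n\le C^n\mu(E)$.

Since $0\le u_j\le1$, we obtain $\int(u-n)_+^n\,d\mu\le n!\,I_n\le(Cn)^n\mu(E)$. For a large constant $C'$ it follows that
\[
\int(u-C'n)_+\,d\mu\le((C'-1)n)^{1-n}(Cn)^n\mu(E)\le4^{-n}\mu(E).
\]
Therefore
\[
\sum_j\int_{E_j}B_jf\,d\mu=\int fu\,d\mu\le C'n\int f\,d\mu+4^{-n}\mu(E).
\]
Now sum over the $\Delta$ residue classes.
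\end{proof}

\subsection{Estimates for the intermediate scales}
The next proposition is the heart of the proof. It says that the averages of a product of adjoint averages hardly depend on the scale.

\begin{proposition}\label{product}
There is a constant $C_0$ with the following property. Let $n\ge1$, $\Delta\ge C_0n$ and $n\Delta\le i_0\le i$. For $1\le r\le n$ let $j_r\ge i+r\Delta$, $|h_r|\le1$ and $\|h_r\|_2\le\rho$. Put $u_r:=M_{j_r}^*h_r$ and $U:=u_1\cdots u_n$. Then
\[
\|M_iU-M_{i_0}U\|_2\le2^{-c\Delta}\rho .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: periodic models.} We choose $C_1,C_2,C_3,C_4,C_0$ in this order, each large in terms of the previous ones. Put
\[
D:=2^{\Delta/C_4},\quad D_r:=D^r,\quad L_r:=2^{j_r}D_r^{-C_3},\quad R_1:=D^{c_*/2},\quad R_r:=D_r^{C_2}\ \ (r\ge2).
\]
Note that $D$ is large and that $L_r\ge2^i$. Let $\sigma_0:=\sigma_{1,2^{i_0}}$ and $\sigma_r:=\sigma_{1,L_r}$. For $l\in\{i,i_0\}$ let $\nu_l$ be the law of $g(m)\gamma$, where $m$ is uniform on $\Lambda_{2^l}$ and $\gamma$ is independent of $m$ with law $\sigma_0$.

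Let $\bu_{r,x}\in\cV_{R_r}$ be the model for $u_r$ from Corollary~\ref{weyl}, and define
\[
e_r(x)^2:=\sum_\gamma(\sigma_r+\nu_i+\nu_{i_0})(\gamma)\,|u_r(\gamma x)-\bu_{r,x}(\gamma)|^2 .
\]
Under each of the three measures, $|\gamma|^2$ has mean $O(L_r^2)$. So \eqref{model} gives $\|e_r\|_2\lesssim R_r^{-c}\rho$. Call $x$ \emph{good} if $e_r(x)\le D_r^{-C_1}$ for $2\le r\le n$. The remaining points form a set of measure $O(D^{-2}\rho^2)$.

We have $2^{i_0}\ge D_n^{C_4}$. Consider a product of at most three functions from $\cV_{D_nR_n}$. By \eqref{VM}, its integral against any of $\sigma_r,\nu_i,\nu_{i_0}$ differs from its mean by at most $2^{-i_0/2}$ times the product of their norms. In particular, on $\cV_{D_nR_n}$ the $L^2$ norms for these measures are within a factor $2$ of $\|\cdot\|$.

\emph{Step 2: the models are multipliers.} Fix a good $x$ and omit it from the notation. Let $r\ge2$. By Step 1, $\|\bu_r\|\le4$. We apply Lemma~\ref{mult} with $t=2^{j_r}$ and $L=L_r$, noting that $t^{1-1/s}/L\le D_r^{C_3-C_4/s}$. For $\Psi\in\cV_{D_{r-1}}$ and $\Phi\in\cV_{D_rR_r}$, replacing $u_r(\gamma x)$ by $\bu_r(\gamma)$ costs at most $2e_r\|\Psi\|_\infty\|\Phi\|$. Using \eqref{VM} and Step 1, we get
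\[
|\langle\bu_r\Psi,\Phi\rangle|\le\|\Psi\|_\eta\|\Phi\|_{-\eta}+D_r^{-1}\|\Psi\|\,\|\Phi\| .
\]
Take $\Phi=\cS_\eta(\bu_r\Psi)$. Let $\eta_0\le c_*$ be a small constant, depending on $C_2$, and let $0\le\eta\le\eta_0$. Then $\|\Phi\|\le(s!D_rR_r)^\eta\|\bu_r\Psi\|_\eta\le D_r\|\bu_r\Psi\|_\eta$. By Lemma~\ref{sobolev}, there is a constant $C_5$ such that
\begin{equation}\label{step}
\|\bu_r\Psi\|_\eta\le2D_r^{C_5\eta^2}\|\Psi\|_\eta,\qquad\Psi\in\cV_{D_{r-1}} .
\end{equation}

\emph{Step 3: truncated products.} Put $\psi_1:=\bu_1$, and for $r\ge2$ put
\[
\psi_r:=\Pi_{D_r}(\bu_r\psi_{r-1}),\qquad\xi_r:=\bu_r\psi_{r-1}-\psi_r .
\]
Both $\Pi_{D_r}$ and $1-\Pi_{D_r}$ are contractions in every norm $\|\cdot\|_\eta$. Taking $\eta=0$ in \eqref{step} gives $\|\psi_r\|\le2^r\|\psi_1\|$.

Let $\varepsilon:=\min\{\eta_0,c_*/(4C_5)\}$. For a given $r$, use \eqref{step} at all the steps $2,\dots,r$ with the same value $\eta=\varepsilon/r$. Since $D_2\cdots D_r\le D^{r^2}$ and $\|\psi_1\|_\eta\lesssim D^{c_*\varepsilon/2}\|\psi_1\|$, we obtain
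\[
\|\xi_r\|_\eta\lesssim2^rD^{C_5\varepsilon^2+c_*\varepsilon/2}\|\psi_1\| .
\]
The components of $\xi_r$ lie in spaces $\cW_q$ with $q>D^r$. So Lemma~\ref{sobolev} gives
\[
\|\xi_r\|\lesssim D^{-c_*\varepsilon}\|\xi_r\|_\eta\lesssim2^rD^{-c_*\varepsilon/4}\|\psi_1\| .
\]
Since $|u_r|\le1$, telescoping shows that for all $\gamma\in G$
\[
|U(\gamma x)-\psi_n(\gamma)|\le|u_1(\gamma x)-\psi_1(\gamma)|+\sum_{r=2}^n\Big(|u_r(\gamma x)-\bu_r(\gamma)|\,\|\psi_{r-1}\|_\infty+|\xi_r(\gamma)|\Big).
\]
Consequently, for $l\in\{i,i_0\}$,
\begin{equation}\label{approx}
\|U(\cdot\,x)-\psi_n\|_{L^2(\nu_l)}\lesssim e_1(x)+2^nD^{-c}\|\psi_1\| .
\end{equation}

\emph{Step 4: conclusion.} Let $l\in\{i,i_0\}$ and $\gamma\in G$. The average of $\psi_n(g(m)\gamma)$ over $\Lambda_{2^l}$ differs from its mean in $m$ by $O(D_n^C2^{-i_0}\|\psi_n\|)$. Put $Z:=M_iU-M_{i_0}U$. By \eqref{approx}, for good $x$,
\[
\Big(\sum_\gamma\sigma_0(\gamma)|Z(\gamma x)|^2\Big)^{1/2}\lesssim e_1(x)+2^nD^{-c}\|\bu_{1,x}\| .
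\]
For the other $x$ the left side is at most $2$. Furthermore,
\[
\|\bu_{1,x}\|\le2e_1(x)+2\|u_1(\cdot\,x)\|_{L^2(\nu_i)},
\]
and the right side has norm $O(\rho)$ in $L^2(X)$. Integrating in $x$ gives $\|Z\|_2\lesssim2^nD^{-c}\rho$. This is the claim, since $\Delta\ge C_0n$.
\end{proof}

Let $J\le2^{C'n}$ for some constant $C'$, and let $\Delta=C''n^2$ be an integer, with $C''$ large in terms of $C'$. Proposition~\ref{product}, applied with $\rho=\mu(E)^{1/2}$ and $i_0=n\Delta$, verifies \eqref{absorb} for $B_j=M_j$ and $K=M_{n\Delta}$. Lemma~\ref{moment} now gives
\begin{equation}\label{middle}
\int\Big(\max_{n\Delta\le j<J}M_jf-4^{-n}\Big)_+d\mu\lesssim n^3\int f\,d\mu,\qquad0\le f\le1 .
\end{equation}

\subsection{Estimates for the large scales}
For a large integer $r$ put
\[
Q_r:=(2^r)!,\qquad J_r:=4^r,\qquad B_{r,j}:=M_j\Theta_{Q_r,2^{j-3r}}\quad(j\ge J_r).
\]
Let $K_rf(x)$ be the average of $f(g(m)x)$ over $m\in[s!Q_r]^k$. Note that $\log Q_{r+1}=o(J_r)$.

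\begin{proposition}\label{large}
For large $r$ we have $\big\|\sup_{j\ge J_r}|M_jf-B_{r,j}f|\big\|_2\lesssim2^{-cr}\|f\|_2$.
\end{proposition}

\begin{proof}
Apply \eqref{decomp} with $R=2^r$. Every $q\le R$ divides $Q_r$, so \eqref{sigma} gives
\begin{equation}\label{single}
\|M_j-B_{r,j}\|=\|(1-\Theta_{Q_r,2^{j-3r}})M_j^*\|\lesssim2^{-cr}.
\end{equation}
We identify operators $\cT_\nu$ with their measures. By \eqref{equi}, the reductions modulo $q$ of $M_j$ and of $B_{r,j}$ are within $O((qQ_r)^C2^{3r-j})$ of measures independent of $j$. We will also use the inequality
\begin{equation}\label{schur}
\sum_\alpha\|Y_\alpha f\|_2^2\le\sup_\alpha\sum_\beta\|Y_\alpha Y_\beta^*\|\,\|f\|_2^2,
\end{equation}
which follows from Schur's test.

\emph{Step 1: one block.} Put $Y_j:=M_j-B_{r,j}$ for $J_r\le j\le J_{r+1}$. If $i,i'\le j-l$ also lie in this range, then
\[
\|(Y_i-Y_{i'})Y_j^*\|\lesssim2^{3r-cl}.
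\]
Indeed, decompose $M_j^*$ by \eqref{decomp} with $R=2^{c'l}$ and $c'$ small, and recall that $B_{r,j}^*=\Theta_{Q_r,2^{j-3r}}M_j^*$. For $q\le R$ and for $q=Q_r$, the reduction of $Y_i-Y_{i'}$ has total variation $O(2^{-J_r/2})$. Since $l\le3J_r$, the bound follows from \eqref{reduce}.

By \eqref{single} and \eqref{schur}, the increments of $Y_jf$ over any non-overlapping intervals have a square function of norm $O(2^{-cr}\|f\|_2)$. Every subinterval of the block is a union of dyadic intervals, with at most two of each of $O(r)$ lengths. This is the Rademacher--Menshov argument, and it gives
\begin{equation}\label{block}
\Big\|\max_{J_r\le j\le J_{r+1}}|M_jf-B_{r,j}f|\Big\|_2\lesssim2^{-cr}\|f\|_2 .
\end{equation}

\emph{Step 2: consecutive moduli.} Now put $Q:=Q_{r+1}$, $J:=J_{r+1}$ and $Y_j:=B_{r+1,j}-B_{r,j}$ for $j\ge J$. Let $\bar Y_j$ be the reduction of $Y_j$ modulo $Q$, and let $\Theta_j:=\Theta_{Q,2^{j+r}}$. For $J\le i\le j$ we have
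\[
\|Y_i\|\lesssim2^{-cr},\qquad\|\Theta_j(Y_i-\bar Y_i)\|\lesssim2^{i-j-r},\qquad\|\bar Y_{i+1}-\bar Y_i\|\lesssim2^{-i/2}.
\]
Thus $Y_j':=Y_j-\Theta_j\bar Y_j$ has norm $O(2^{-cr})$. The operators $Y_i'$ and $Y_i'\bar Y_j^*$ reduce to zero modulo $Q$, and hence modulo $Q_r$. So \eqref{reduce} gives $\|Y_i'(Y_j')^*\|\lesssim2^{4r+i-j}$. By \eqref{schur}, $\sum_j\|Y_j'f\|_2^2\lesssim2^{-cr}\|f\|_2^2$. Next write
\[
\Theta_j\bar Y_jf=\Theta_j(\bar Y_J-Y_J)f+\Theta_jY_Jf+\sum_{J\le i<j}\Theta_j(\bar Y_{i+1}-\bar Y_i)f .
\]
We sum the norms of the first term over $j$ and apply \eqref{HL} to the other terms. This gives
\begin{equation}\label{consec}
\Big\|\sup_{j\ge J_{r+1}}|B_{r+1,j}f-B_{r,j}f|\Big\|_2\lesssim2^{-cr}\|f\|_2 .
\end{equation}

Finally, for $r'\ge r$ and $J_{r'}\le j<J_{r'+1}$ we have
\[
M_j-B_{r,j}=(M_j-B_{r',j})+\sum_{r\le l<r'}(B_{l+1,j}-B_{l,j}).
\]
It remains to sum \eqref{block} and \eqref{consec}.
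\end{proof}

The operators $B_j:=B_{r,j}$ satisfy \eqref{absorb} with $K=K_r$ and $\Delta=3r+n$, and with no error term. To see this, let $U$ be as in \eqref{absorb}. By \eqref{sigma}, for $\gamma\in G(Q_r)$,
\[
U(\gamma x)\le\exp(n2^{-i-n}|\gamma|)\,U(x)\le\exp(2^{-i}|\gamma|)\,U(x).
\]
Let $\bar m\in[s!Q_r]^k$ be the residue of $m\in\Lambda_{2^i}$. Then $\gamma g(m)g(\bar m)^{-1}$ lies in $G(Q_r)$ and has length at most $|\gamma|+C2^i$. Hence $U(\gamma g(m)x)\lesssim\exp(2^{-i}|\gamma|)U(g(\bar m)x)$. Averaging in $\gamma$ and $m$ gives $B_iU\lesssim K_rU$. By Lemma~\ref{moment} and monotone convergence,
\begin{equation}\label{periodic}
\int\Big(\sup_{j\ge J_r}B_{r,j}f-4^{-n}\Big)_+d\mu\lesssim n(r+n)\int f\,d\mu,\qquad0\le f\le1 .
\end{equation}

\subsection{Conclusion of the proof}
\emph{Proof of \eqref{goal}.} Choose $r\simeq n$ so large that $Z:=\sup_{j\ge J_r}|M_jf-B_{r,j}f|$ satisfies $\|Z\|_2\le4^{-n}\|f\|_2$. Then
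\[
\int(Z-4^{-n})_+\,d\mu\le4^n\|Z\|_2^2\le\int f\,d\mu .
\]
Take $J=J_r$, and let $\Delta\simeq n^2$ be as in \eqref{middle}. We have
\[
M_*f\le\sum_{j<n\Delta}M_jf+\max_{n\Delta\le j<J}M_jf+\sup_{j\ge J}B_{r,j}f+Z .
\]
Now \eqref{goal} follows from \eqref{middle} and \eqref{periodic}.

\emph{The maximal inequalities.} Let $f\ge0$, and put $f_l:=\min\{f,2^l\}-\min\{f,2^{l-1}\}$ for $l\ge0$. Then $f\le\frac12+\sum_lf_l$. Apply \eqref{goal} to $2^{1-l}f_l$ with $n=l+2$. Since $\sum_{l\ge0}3\cdot2^{l-1}4^{-l-2}<\frac14$, we get
\[
\int_{\{M_*f>1\}}M_*f\,d\mu\le4\int\big(M_*f-\tfrac34\big)_+d\mu\lesssim\sum_{l\ge0}(l+2)^3\int f_l\,d\mu\lesssim\int_{\{f>1/2\}}f\log^3(e+f)\,d\mu .
\]
By \eqref{lattice}, $A_*f$ is bounded by a constant multiple of the function $M_*f$ associated with a centered cube containing $\Omega$. Rescaling $f$ gives \eqref{modular}.

For $p\in(1,2]$, multiply \eqref{modular} by $(p-1)\lambda^{p-2}$ and integrate in $\lambda$. This yields
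\[
\|A_*f\|_p^p\lesssim(p-1)\|f\|_p^p\int_0^C\tau^{p-2}\log^3(e+1/\tau)\,d\tau\lesssim(p-1)^{-3}\|f\|_p^p .
\]
For $p>2$ use $A_*f\le(A_*|f|^{p/2})^{2/p}$. This proves \eqref{Lp}.

\emph{Pointwise convergence.} Let $P_r$ be the orthogonal projection of $L^2(X)$ onto the $G(Q_r)$-invariant functions. If $f$ is invariant, then $f(g(m)x)$ is periodic in $m$, so $B_{r,j}f\to K_rf$ almost everywhere. If $f=h-h\circ\gamma$ with $h\in L^2(X)$ and $\gamma\in G(Q_r)$, then $\sum_j\|B_{r,j}f\|_2<\infty$ by \eqref{sigma}. These two kinds of functions span a dense subspace of $L^2(X)$. By Proposition~\ref{large} and \eqref{Lp},
\[
\Big\|\limsup_{j\to\infty}|M_jf-K_rP_rf|\Big\|_2\lesssim2^{-cr}\|f\|_2,\qquad f\in L^2(X).
\]
Hence $M_jf$ converges almost everywhere to the $L^2$ limit of $K_rP_rf$, which does not depend on $\Omega$. Replacing $\Omega$ by $\beta\Omega$, we see that $A_{\beta2^j}f$ has the same limit for every rational $\beta\in[1,2]$.

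If $f$ is also bounded, \eqref{lattice} gives $|A_tf-A_{t'}f|\lesssim\|f\|_\infty(|t-t'|+1)/t$ for $t\le t'\le2t$. So $A_tf$ converges almost everywhere for $f\in L^2\cap L^\infty$. The general case follows by truncating $f$ and applying \eqref{modular} or \eqref{Lp} to the remainder. \qed

\subsection{Comments and remarks}\label{remarks}
\begin{enumerate}
\item The exponent $3$ arises as follows. Lemma~\ref{moment} costs the order $n$ of the moment times the separation $\Delta$. The separation must overcome the $2^{O(n^2)}$ choices of $n$ intermediate scales, which leads to $\Delta\simeq n^2$.
\item We have not determined the best exponent. For the squares on $\ZZ$, testing on a point mass shows that the norm of $A_*$ on $\ell^p$ is at least $c(p-1)^{-1}$. So the best exponent in \eqref{Lp} lies in $[1,3]$. For almost everywhere convergence, \cite{BM} shows that the class cannot be enlarged to $L^1$.
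\item The argument uses the Hilbert space structure of a single average in Proposition~\ref{inverse}. It does not settle the Furstenberg--Bergelson--Leibman conjecture for products of several functions.
\end{enumerate}

\end{document}
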